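\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}
\title[A Brownian particle among moving traps]{On the displacement of a Brownian particle which survives among moving traps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This article studies a Brownian particle in $\R^d$ which is conditioned to avoid a Poisson system of Brownian traps up to time $t$. We determine the exponent of its maximal displacement in every dimension. It equals $1/3$ for $d=1$, $0$ for $d=2$, $1/4$ for $d=3$, and $1/2$ for $d\ge4$. Moreover, the particle is subdiffusive if and only if $d\le 4$. No smallness of the parameters is assumed. The particle is treated as a moving inclusion of zero temperature, and the bounds are obtained from time-dependent variations of this inclusion.
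\end{abstract}
\keywords{Moving traps, subdiffusivity, heat equation, time-dependent shape variation}
\maketitle

\section{Introduction}
A diffusing particle which is killed by diffusing traps is the basic model for the reaction $A+B\to B$. It also describes the detection of a target by a mobile network. A central question is how far the particle travels when it is conditioned to survive for a long time $t$. For \emph{immobile traps}, this question has a detailed theory, see \cite{Sz}. For \emph{moving traps}, only partial answers are available.

The leading order of the survival probability is studied in \cite{BL,BB,DGRS,MOBC,PSSS}. An important tool there is the Pascal principle, which says that a particle at rest has the best chance to survive, see also \cite{PS}. The conditioned path is harder to describe. For the lattice model with $d=1$, Athreya, Drewitz and Sun \cite{ADS1} showed that the maximal displacement lies between $ct^{1/3}$ and $t^{11/24+\varepsilon}$, and they conjectured the exponent $1/3$. \"Oz \cite{Oz} treated the Brownian model considered here and lowered the upper exponent to $5/11$. For the lattice model with $d\ge6$ and a small killing rate, an invariance principle is proved in \cite{ADS3}. To the best of our knowledge, the exponent for $d=1$ has remained open, and for $2\le d\le5$ it was not known whether the particle is diffusive. We refer to \cite{ADS2} for a survey.

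We take the viewpoint of time-dependent shapes from the article \cite{BHT} by Br\"ugger, Harbrecht and Tausch on the detection of a moving inclusion of zero temperature. They vary the space-time tube of the inclusion horizontally, transport the problem back to a reference tube, and express the variation of their functional through a state and an adjoint state. Our argument has a formal resemblance to this scheme. We study the heat which is absorbed by a moving ball, since this functional is the energy of the conditioned path. A perturbation of identity gives the lower bounds on the displacement for $d\ge3$. For the upper bounds, we use a finite variation, which reflects parts of the tube in a hyperplane. The reference tube is then the folded one. The variation becomes a ferromagnetic interaction, whose strength we bound from below by a product of a state, a heat kernel and an adjoint state.

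Several further ideas come from elsewhere. Embedding Ising spins by a reflection goes back to Wolff \cite{Wo}, see \cite{CP} for rigorous applications. Reflections of Wiener sausages are used in \cite{PS}. Lemma~\ref{lem.sign} is an instance of Griffiths' first inequality \cite{KS}. Lemma~\ref{lem.gauss} is modelled on the comparison of random graph homomorphisms with a random walk in \cite{BHM}, and the symmetric shift in Section~\ref{sec.lower} is the device of Pfister \cite{Pf}. For Brownian paths with pair interactions, displacement bounds are derived in \cite{BSS} from the Gaussian correlation inequality. Our interaction is not a pair interaction, and we do not use that inequality.

Section~\ref{sec.problem} introduces the model and states the results. The two kinds of shape variations are computed in Section~\ref{sec.variation}. They are applied in Section~\ref{sec.lower} to the lower bounds and in Section~\ref{sec.upper} to the upper bounds. Section~\ref{sec.conclusion} lists what remains open, and Appendix~\ref{sec.appendix} contains the estimate of the interaction for $d\le3$.

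\section{Problem formulation}\label{sec.problem}
\subsection{Model problem}
Let $d\ge1$ and $\lambda,\kappa>0$. The traps start from a Poisson process of intensity $\lambda$ in $\R^d$ and perform independent standard Brownian motions. The particle $X$ is an independent Brownian motion with $X_0=0$ and covariance $\kappa s\,\mathrm{Id}$ at time $s$. Its law on $C([0,t];\R^d)$ is called $\PP$. The particle is killed as soon as its distance to a trap is at most $1$. Other radii and trap diffusivities are covered by scaling.

Let $Z_t$ be the probability of survival up to time $t$, averaged over the particle and the traps. Let $\mu_t$ be the law of $X$ conditioned on survival, and let $\EE_t$ be the expectation under $\mu_t$. We set $\|X\|=\max_{s\le t}|X_s|$.

\begin{theorem}\label{thm.exponent}
Let
\[
\xi_1=\tfrac13,\qquad \xi_2=0,\qquad \xi_3=\tfrac14,\qquad \xi_d=\tfrac12\quad\text{for }d\ge4.
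\]
For all $d\ge1$, $\lambda,\kappa>0$ and $\varepsilon>0$, it holds
\[
\lim_{t\to\infty}\mu_t\big(t^{\xi_d-\varepsilon}\le\|X\|\le t^{\xi_d+\varepsilon}\big)=1 .
\]
\end{theorem}

The next theorem separates $d=4$ from the higher dimensions. We put $a_3(t)=t^{1/4}$, $a_4(t)=(t/\log t)^{1/2}$ and $a_d(t)=t^{1/2}$ for $d\ge5$.

\begin{theorem}\label{thm.critical}
Let $\lambda,\kappa>0$.
\begin{enumerate}
\item[(i)] For every $d$, there are $c,C>0$ such that $\mu_t(\|X\|\ge x\sqrt t)\le Ce^{-cx^2}$ for all $x,t>0$.
\item[(ii)] For $d\ge3$, it holds $\lim_{x\to0}\limsup_{t\to\infty}\mu_t\big(|X_t|\le x\,a_d(t)\big)=0$.
\item[(iii)] For $d=4$, it holds $\|X\|/\sqrt t\to0$ in $\mu_t$-probability.
\end{enumerate}
\end{theorem}

Hence, the displacement is $o(\sqrt t)$ for $d\le4$ and of exact order $\sqrt t$ for $d\ge5$. We also obtain the exponent of the correction to the asymptotics of Bray and Blythe \cite{BB}.

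\begin{corollary}\label{cor.survival}
For $d=1$, it holds $-\log Z_t=2\lambda\sqrt{2t/\pi}+t^{1/3+o(1)}$.
\end{corollary}

Throughout, $c$ and $C$ denote positive constants. They may depend on $d,\lambda,\kappa$ and on parameters which have been fixed, but not on $t$ or on the path.

\subsection{Reformulation as a time-dependent shape problem}
Let $m$ be the $\sigma$-finite law of a two-sided standard Brownian motion $Y$ for which $Y_0$ is distributed by Lebesgue measure. For every $s$, the position $Y_s$ is again distributed by Lebesgue measure. Given $Y_s$, the past and the future are independent Brownian motions. We say that $Y$ \emph{hits} a continuous path $f$ during $I$ if $|Y_s-f_s|\le1$ for some $s\in I$. With
\[
J(f)=m\big(Y\text{ hits }f\text{ during }[0,t]\big),
\]
the Poisson property gives
\begin{equation}\label{eq.gibbs}
\mu_t(\mathrm{d}f)=Z_t^{-1}e^{-\lambda J(f)}\,\PP(\mathrm{d}f).
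\end{equation}
The functional $J$ is finite and invariant under rigid motions of $\R^d$.

To interpret $J$, consider the tube $\{(s,x):0<s<t,\ |x-f_s|>1\}$. Let $v(s,x)$ and $p(s,x)$ be the probabilities that a trap with $Y_s=x$ does not hit $f$ during $[0,s]$ and during $[s,t]$, respectively. These are the probabilistic solutions of
\[
\partial_sv=\tfrac12\Delta v,\quad v(0,\cdot)=1,\qquad\text{and}\qquad
-\partial_sp=\tfrac12\Delta p,\quad p(t,\cdot)=1,
\]
in the tube, with the value zero on the moving ball. They are the state and the adjoint state, and $J(f)=\int(1-v(t,x))\dd x$ is the heat absorbed by the inclusion.

We write $\osc_If$ for the diameter of $f(I)$ and set $w_I(f)=(1+\osc_If)^d$.

\begin{lemma}\label{lem.hits}
Let $I_1,\dots,I_j$ be successive intervals of length at most $1$, separated by gaps $g_1,\dots,g_{j-1}>0$. For continuous paths $f_1,\dots,f_j$, it holds
\[
m\big(Y\text{ hits }f_i\text{ during }I_i\text{ for all }i\big)\le C^j\prod_{i=1}^jw_{I_i}(f_i)\prod_{i=1}^{j-1}g_i^{-d/2}.
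\]
\end{lemma}
\begin{proof}
Given the increments of $Y$ on $I_i$, the positions at the start of $I_i$ which lead to a hit lie in a ball of radius $1+\osc_{I_i}f_i+\osc_{I_i}Y$. Its expected volume is at most $Cw_{I_i}(f_i)$. This proves the case $j=1$. For $i\ge2$, condition on the path up to the end of $I_{i-1}$. The position at the start of $I_i$ then has a density bounded by $g_{i-1}^{-d/2}$, and the claim follows by induction.
\end{proof}

\section{Computation of the shape variations}\label{sec.variation}
\subsection{Perturbation of identity}
We first deform the tube by the horizontal maps $(s,x)\mapsto(s,x\pm sz)$, where $z\in\R^d$. Thus, $f$ is replaced by $f^\pm_s=f_s\pm sz$. On the reference tube, the deformation appears as a drift of the traps.

For $t\ge2$, divide $[0,t]$ into $n=\lceil t\rceil$ intervals $I_1,\dots,I_n$ of equal length and abbreviate $w_k=w_{I_k}(f)$. We set $\psi(t)=\sum_{l=1}^nl^{1-d/2}$. For $d\ge3$, the number $\sqrt{t/\psi(t)}$ is comparable to $a_d(t)$.

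\begin{lemma}\label{lem.second}
For $|z|\le1$, it holds
\[
J(f^+)+J(f^-)-2J(f)\le C|z|^2\psi(t)\sum_{k=1}^nw_k^2 .
\]
\end{lemma}
\begin{proof}
Let $Y$ start at the origin, denote its expectation by $\mathrm{E}$, and let $W_k$ be the union of the closed unit balls centred at $f_s-Y_s$ with $s\in I_k$. Then $J(f)=\mathrm{E}|\bigcup_kW_k|$. Splitting according to the first return gives
\[
\Big|\bigcup_kW_k\Big|=\sum_k|W_k|-\sum_k\sum_{l=1}^{n-k}\rho_{k,l},\qquad
\rho_{k,l}=\Big|(W_k\cap W_{k+l})\setminus\bigcup_{k<j<k+l}W_j\Big|.
\]
Each term $\rho$ in these sums depends only on the increments of $Y$ on one interval. Its length $b$ is at most $1$ for $|W_k|$ and at most $2l$ for $\rho_{k,l}$. Let $\zeta$ be the total increment of $Y$ on this interval. By the Cameron--Martin formula, the second difference of $\mathrm{E}\rho$ between $f^+$, $f^-$ and $f$ equals
\[
2\,\mathrm{E}[\rho M],\qquad M=\cosh(z\cdot\zeta)\,e^{-|z|^2b/2}-1 .
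\]
For $\rho=|W_k|$, we use $M\le|z|^2|\zeta|^2e^{|\zeta|}$ and $|W_k|\le Cw_k(1+\osc_{I_k}Y)^d$. This gives the contribution $C|z|^2w_k$ at most.

The terms $\rho_{k,l}$ carry a minus sign, so we use $M\ge-|z|^2b/2$. Lemma~\ref{lem.hits}, applied with $j=1$ if $l=1$ and with $j=2$ otherwise, shows $\mathrm{E}\rho_{k,l}\le Cl^{-d/2}w_kw_{k+l}$. Their contribution is therefore at most $C|z|^2l^{1-d/2}w_kw_{k+l}$. Summing and using $2w_kw_{k+l}\le w_k^2+w_{k+l}^2$ proves the lemma.
\end{proof}

\subsection{Reflection of the tube}
Fix a hyperplane $\{x^i=y\}$, called the \emph{wall}, and let $\theta$ be the reflection in it. The \emph{height} of a point is $h(x)=|x^i-y|$. We denote by $\bar x$ the point among $x$ and $\theta x$ which lies in $\{x^i\ge y\}$. Then
\begin{equation}\label{eq.fold}
|\theta\bar x-\bar x'|^2=|\bar x-\bar x'|^2+4h(x)h(x'),\qquad |\theta\bar x-\bar x'|\ge h(x)+h(x').
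\end{equation}
The \emph{excursions} of a folded path $\bar f$ are the components of $\{s\in[0,t]:h(\bar f_s)>0\}$. For a family $\sigma$ of signs, one for each excursion, let $f^\sigma$ be the path obtained from $\bar f$ by reflecting the excursions with negative sign.

A trap $Y$ has a \emph{contact} at time $s\in[0,t]$ if $|\bar Y_s-\bar f_s|\le1$. The contact is \emph{firm} if also $|\theta\bar Y_s-\bar f_s|\le1$. By \eqref{eq.fold}, a contact is firm if one of the two heights vanishes, and it is not firm if one of them exceeds $1$.

\begin{lemma}\label{lem.ising}
There are a constant $K_*$ and summable numbers $K_F\ge0$, indexed by the finite sets $F$ of excursions of even cardinality and depending only on $\bar f$, such that
\begin{equation}\label{eq.ising}
-\lambda J(f^\sigma)=K_*+\sum_FK_F\prod_{j\in F}\sigma_j\qquad\text{for all }\sigma .
\end{equation}
Moreover, let $j\ne j'$ be excursions, and let $\mathcal B$ be a measurable set of traps with the following properties:
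\begin{enumerate}
\item[(a)] no contact is firm, and all contacts lie in one excursion of $\bar Y$;
\item[(b)] at most $N$ excursions of $\bar f$ contain a contact, and $j,j'$ are among them.
\end{enumerate}
Then $K_{\{j,j'\}}\ge\lambda2^{-N}m(\mathcal B)$.
\end{lemma}
\begin{proof}
Under $m$ and given $\bar Y$, the signs of the excursions of $Y$ are independent and uniform. A trap without contact does not hit $f^\sigma$, and a trap with a firm contact hits $f^\sigma$, whatever the signs are. Let $\mathcal A$ be the set of traps with a contact. It satisfies $m(\mathcal A)\le2J(\bar f)<\infty$. Let $\mathcal A_0\subset\mathcal A$ consist of the traps without a firm contact.

For $Y\in\mathcal A_0$, the contact times form a compact set on which both heights are positive. This set thus meets only finitely many excursions of either path. For an excursion $e$ of $\bar Y$ with a contact, let $F_e$ be the set of excursions of $\bar f$ which share a contact time with $e$. The trap misses $f^\sigma$ if and only if the sign of each such $e$ equals $-\sigma_j$ for all $j\in F_e$. For one $e$, this has the probability
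\[
\pi_e(\sigma)=\frac12\prod_{j\in F_e}\frac{1+\sigma_j}2+\frac12\prod_{j\in F_e}\frac{1-\sigma_j}2
=2^{-|F_e|}\sum_{\substack{F\subset F_e\\ |F|\text{ even}}}\ \prod_{j\in F}\sigma_j .
\]
Consequently,
\[
J(f^\sigma)=m(\mathcal A)-\int_{\mathcal A_0}\prod_e\pi_e(\sigma)\dd m .
\]
After using $\sigma_j^2=1$, the integrand is a combination of even products of signs. Its coefficients are nonnegative and sum to at most $1$. Integration yields \eqref{eq.ising}. For $Y\in\mathcal B$, there is a single factor $\pi_e$, in which $\sigma_j\sigma_{j'}$ has a coefficient of at least $2^{-N}$.
\end{proof}

For two times $s,s'$ in the excursions $j,j'$, we set $K(s,s')=K_{\{j,j'\}}$ if $j\neq j'$ and $K(s,s')=\infty$ if $j=j'$.

\begin{lemma}\label{lem.sign}
Let either $f=X$ with any fixed wall, or $f=X-X_r$ for a fixed time $r$ with the wall $\{x^i=0\}$. If $h(\bar f_s)$ and $h(\bar f_{s'})$ are positive, then
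\[
\mu_t\big(f_s\text{ and }f_{s'}\text{ lie on opposite sides of the wall}\ \big|\ \bar f\big)\le\frac1{1+e^{2K(s,s')}} .
\]
In particular, the product of the two signs has a conditional expectation of at least $\tanh K(s,s')\ge0$.
\end{lemma}
\begin{proof}
Under $\PP$ and given $\bar f$, the signs are independent and uniform. The only exception is the first sign in the case $f=X$, which is fixed if the origin is off the wall. Since \eqref{eq.ising} is even in $\sigma$, we may randomize this sign without changing the law of $\sigma_j\sigma_{j'}$. By \eqref{eq.gibbs} and the translation invariance of $J$, the conditional law under $\mu_t$ is the uniform law weighted by the exponential of \eqref{eq.ising}.

Assume $j\ne j'$, write $K=K_{\{j,j'\}}$, and let $G$ be the exponential of the sum in \eqref{eq.ising} without the term $F=\{j,j'\}$. Let $b_\pm$ be the integrals of $G$ over $\{\sigma_j\sigma_{j'}=\pm1\}$ with respect to the uniform law. Every product of signs has the mean $0$ or $1$. Expanding the exponential therefore gives $b_+-b_-\ge0$. The probability in question is $b_-e^{-K}/(b_+e^K+b_-e^{-K})\le1/(1+e^{2K})$.
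\end{proof}

\subsection{A Gaussian bound}
The nonnegativity in Lemma~\ref{lem.sign} already shows that the particle is at most diffusive.

\begin{lemma}\label{lem.gauss}
For $0\le s\le r\le t$, $\alpha\in\R$ and every coordinate $i$, it holds
\begin{equation}\label{eq.cosh}
\EE_t\cosh\big(\alpha(X^i_r-X^i_s)\big)\le e^{\kappa\alpha^2(r-s)/2}.
\end{equation}
For every interval $I\subset[0,t]$ and $x>0$, it holds
\begin{equation}\label{eq.osc}
\mu_t\big(\osc_IX\ge x\sqrt{|I|}\big)\le Ce^{-cx^2}.
\end{equation}
\end{lemma}
\begin{proof}
Put $\phi_u=\alpha(X^i_u-X^i_s)$ and let $s\le u<u'\le r$. Lemma~\ref{lem.sign} for $f=X-X_u$ and the times $s,u'$ gives $\EE_t[\sinh\phi_u\sinh(\phi_{u'}-\phi_u)]\le0$. We apply the addition formula for $\cosh$ along a partition $(u_k)$ of $[s,r]$ and obtain
\[
\EE_t\cosh\phi_r-1\le\EE_t\sum_k\cosh\phi_{u_k}\big(\cosh(\phi_{u_{k+1}}-\phi_{u_k})-1\big).
\]
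As the mesh tends to zero, the sum converges to $\frac{\kappa\alpha^2}2\int_s^r\cosh\phi_u\dd u$ in $L^2(\PP)$. It also converges in $L^1(\mu_t)$, because the density in \eqref{eq.gibbs} is bounded. Gronwall's inequality now proves \eqref{eq.cosh}.

It follows that $\mu_t(|X^i_r-X^i_s|\ge x\sqrt{r-s})\le2e^{-x^2/(2\kappa)}$. Hence, outside an event of probability $Ce^{-cx^2}$, all increments over the dyadic subintervals of $I$ of generation $k\ge0$ are bounded by $x\sqrt{(k+1)2^{-k}|I|}$. Summing over $k$ and rescaling $x$ gives \eqref{eq.osc}.
\end{proof}

The choice $I=[0,t]$ proves Theorem~\ref{thm.critical}\,(i), and with it the upper bound of Theorem~\ref{thm.exponent} for $d\ge4$.

\section{Lower bounds on the displacement}\label{sec.lower}
\begin{proof}[Proof of Theorem~\ref{thm.critical}\,\textup{(ii)}]
Let $\Lambda\ge1$, and let $\mathcal G$ be the set of paths with $\sum_kw_k^2\le\Lambda t$. By \eqref{eq.osc}, we have $\mu_t(\mathcal G^c)\le C/\Lambda$. Put $a=\sqrt{t/\psi(t)}$ and let $|z|\le a/t$. For a measurable set $\mathcal E\subset\mathcal G$, let $\mathcal E^\pm_z$ be its images under $f\mapsto f^\pm$. The Cameron--Martin formula gives
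\[
\mu_t(\mathcal E_z^\pm)=\frac1{Z_t}\int_{\mathcal E}\exp\Big(-\lambda J(f^\pm)\mp\frac{z\cdot f_t}\kappa-\frac{|z|^2t}{2\kappa}\Big)\PP(\mathrm{d}f).
\]
Since $|z|^2t\psi(t)\le1$, the Cauchy--Schwarz inequality and Lemma~\ref{lem.second} imply
\[
\mu_t(\mathcal E)\le e^{C\Lambda}\sqrt{\mu_t(\mathcal E_z^+)\,\mu_t(\mathcal E_z^-)}\le e^{C\Lambda}\big(\mu_t(\mathcal E_z^+)+\mu_t(\mathcal E_z^-)\big).
\]
Take $\mathcal E=\mathcal G\cap\{|f_t|\le a/(4N)\}$ and $z=\frac{ja}{Nt}\mathbf e_1$ for $j=1,\dots,N$. The resulting $2N$ sets are disjoint, so that
\[
\mu_t\big(|X_t|\le a/(4N)\big)\le C/\Lambda+e^{C\Lambda}/N .
\]
We let first $N$ and then $\Lambda$ tend to infinity.
\end{proof}

This contains the lower bound of Theorem~\ref{thm.exponent} for $d\ge3$. The other two dimensions need only the classical estimates
\begin{equation}\label{eq.smallball}
ce^{-Ct/r^2}\le\PP(\|X\|\le r)\le Ce^{-ct/r^2}.
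\end{equation}
For $d=2$, Jensen's inequality and Lemma~\ref{lem.hits} give $Z_t\ge e^{-Ct}$. Hence, $\mu_t(\|X\|\le t^{-\varepsilon})\le C\exp(Ct-ct^{1+2\varepsilon})\to0$.

For $d=1$, we repeat the known argument of \cite{ADS1,Oz}. With $Y_0=0$, the symmetry of $Y$ shows $J(f)=2+\mathrm{E}[\max(Y+f)+\max(Y-f)]$. Therefore,
\begin{equation}\label{eq.pascal}
J(0)\le J(f)\le J(0)+2\|f\|,\qquad J(0)=2+2\sqrt{2t/\pi}.
\end{equation}
Together with \eqref{eq.smallball} for $r=t^{1/3}$, this yields
\begin{equation}\label{eq.Zlower}
Z_t\ge\exp\big(-\lambda J(0)-Ct^{1/3}\big)\qquad\text{for }t\ge1.
\end{equation}
We conclude that $\mu_t(\|X\|\le t^{1/3-\varepsilon})\le C\exp(Ct^{1/3}-ct^{1/3+2\varepsilon})\to0$.

\section{Upper bounds on the displacement}\label{sec.upper}
\subsection{Dimensions one, two and three}
We show that a path with $\|X\|\le R$ almost always satisfies $\|X\|\le R/2$, as long as $R\ge t^{\xi_d+\varepsilon}$. Fix $\varepsilon\in(0,1/8)$ and put
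\[
\delta=\varepsilon/2,\qquad k_*=\lceil2/\delta\rceil+1,\qquad\eta=10^{-k_*}/(6\sqrt d),\qquad\ell=\log t .
\]
For $t^{\xi_d+\varepsilon}\le R\le t^{1/2}\ell^{1/8}$, we introduce one length and two time scales,
\[
A=\eta R,\qquad D=R^2\ell^{-1/2},\qquad\tau_0=\beta A^2/\ell .
\]
All statements below hold for sufficiently large $t$, uniformly in $R$. In particular, $1\le\tau_0\le D\le t/60$. Define
\[
\omega(T)=\max_i\ \max\big\{|X^i_r-X^i_s|:s,r\in[0,t],\ |r-s|\le T\big\}.
\]
By \eqref{eq.osc} and a union bound, we can fix the constant $\beta>0$ so small that
\begin{equation}\label{eq.base}
\mu_t\big(\omega(\tau_0)>A/4\big)\le1/t .
\end{equation}

The following lemma says that two pieces of the folded tube which keep away from the wall are strongly coupled. It is proved in Appendix~\ref{sec.appendix}.

\begin{lemma}\label{lem.coupling}
Let $d\le3$ and
\begin{equation}\label{eq.scales}
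20D\le T\le t/3,\qquad\max\{\tau_0,t^{-\delta}T\}\le\tau\le T/10 .
\end{equation}
Let $L,L'\subset[0,t]$ be intervals of length $\tau$ which have a distance of at least $4T/5$ and lie in a common interval of length $3T$. Assume that
\begin{enumerate}
\item[(1)] $\bar f$ stays within the distance $2R$ of a point of the wall;
\item[(2)] $h(\bar f)$ varies by at most $A/4$ on every interval of length $\tau_0$;
\item[(3)] $h(\bar f)\ge A$ on $L\cup L'$.
\end{enumerate}
Then $K(s,s')\ge t^{\varepsilon/2}$ for $s\in L$ and $s'\in L'$.
\end{lemma}

With this estimate, a bound on the oscillation passes from the time scale $\tau$ to the much longer time scale $T$ and loses only a constant factor.

\begin{lemma}\label{lem.step}
If \eqref{eq.scales} holds and $a\ge A$, then
\[
\mu_t\big(\|X\|\le R,\ \omega(\tau_0)\le A/4,\ \omega(\tau)\le a,\ \omega(T)>10a\big)\le Ct^2\exp(-t^{\varepsilon/2}).
\]
\end{lemma}
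\begin{proof}
Cover $[0,t]$ by a fixed family of at most $t+1$ subintervals of length $\tau$. On the event under consideration, there are $i$ and $s<r\le s+T$ with $|X_r^i-X_s^i|>10a$. Since $T\le t/3$, one of the times $r+T$ and $s-T$ lies in $[0,t]$. Its distances to $s$ and $r$ are between $T$ and $2T$. Hence, there are two times at a distance between $T$ and $2T$ at which the values of $X^i$ differ by more than $5a$.

Choose $y\in a\mathbb Z$ between these two values and at a distance of at least $2a$ from both. Then $|y|\le R$. Let $L,L'$ be members of the family which contain the two times. They are placed as required in Lemma~\ref{lem.coupling}. Since $\omega(\tau)\le a$, the path has a height of at least $a$ over the wall $\{x^i=y\}$ on $L\cup L'$, and it lies on opposite sides on $L$ and on $L'$. Conditions (1)--(3) hold for $\bar X$, where the point of the wall is $y\mathbf e_i$.

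For fixed $(i,y,L,L')$, conditions (1)--(3) depend only on $\bar X$. By Lemmas~\ref{lem.sign} and~\ref{lem.coupling}, they occur together with opposite sides with a probability of at most $\exp(-t^{\varepsilon/2})$. There are at most $Ct^2$ choices of $(i,y,L,L')$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm.exponent} for $d\le3$]
Let $T_1<\dots<T_k=t/3$ be those of the numbers $t^{1-j\delta/2}/3$, $j=0,1,\dots$, which are at least $20D$. Then $k\le k_*$. Put $T_0=\tau_0$. Since $T_1<20Dt^{\delta/2}\le\tau_0t^\delta$, every pair $(\tau,T)=(T_{j-1},T_j)$ satisfies \eqref{eq.scales}.

We use \eqref{eq.base} and apply Lemma~\ref{lem.step} with $a=10^{j-1}A$ for $j=1,\dots,k$. Outside an event of probability $2/t$, the bound $\|X\|\le R$ thus implies $\omega(t/3)\le10^{k_*}A$. This gives $\|X\|\le3\sqrt d\,10^{k_*}A=R/2$, and we have shown
\[
\mu_t(R/2<\|X\|\le R)\le2/t .
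\]
Summing over $O(\ell)$ dyadic values of $R$ and using Theorem~\ref{thm.critical}\,(i), we arrive at
\[
\mu_t\big(\|X\|>t^{\xi_d+\varepsilon}\big)\le C\ell/t+C\exp(-c\ell^{1/4})\to0. \qedhere
\]
\end{proof}

Theorem~\ref{thm.exponent} is now completely proved.

\begin{proof}[Proof of Corollary~\ref{cor.survival}]
For large $t$, Theorem~\ref{thm.exponent}, \eqref{eq.pascal} and \eqref{eq.smallball} give
\[
Z_t\le2e^{-\lambda J(0)}\,\PP\big(\|X\|\le t^{1/3+\varepsilon}\big)\le C\exp\big(-\lambda J(0)-ct^{1/3-2\varepsilon}\big).
\]
The opposite bound is \eqref{eq.Zlower}.
\end{proof}

\subsection{Dimension four}
For $d=4$, the coupling is of order one on every diffusive scale. It therefore removes a part of the variance on each of these scales.

\begin{proof}[Proof of Theorem~\ref{thm.critical}\,\textup{(iii)}]
Let $V(T)$ be the supremum of $T^{-1}\EE_t(X^1_{s+T}-X^1_s)^2$ over all $t$ and all $[s,s+T]\subset[0,t]$. By \eqref{eq.cosh}, we have $V\le\kappa$. By Lemma~\ref{lem.sign}, increments over adjacent intervals have a nonpositive product in the mean, so that $TV(T)$ is subadditive. Hence, $V(T)\to V_*:=\inf V$ as $T\to\infty$.

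It suffices to prove $V_*=0$. Indeed, we then have $X_{jt/N}/\sqrt t\to0$ in probability for fixed $1\le j\le N$. By \eqref{eq.osc}, the oscillations between these times exceed $x\sqrt t$ with a probability of at most $CNe^{-cNx^2}$, which is small for large $N$.

\emph{Step 1.} Assume $V_*>0$, and let $n$ be a large integer which is fixed below. For large $T$, choose $t$ and $[s,s+nT]\subset[0,t]$ such that
\[
\Delta_k=X^1_{s+kT}-X^1_{s+(k-1)T}\qquad\text{and}\qquad S_k=\Delta_1+\dots+\Delta_k
\]
satisfy $\EE_tS_n^2\ge(V_*-1/T)nT$. We have $\EE_t\Delta_k^2\le V(T)T$, and all mixed terms in $\EE_tS_n^2=\sum_k\EE_t\Delta_k^2+2\sum_k\EE_tS_k\Delta_{k+1}$ are nonpositive. Therefore,
\begin{equation}\label{eq.defect}
-\EE_t[S_k\Delta_{k+1}]=o(T)\qquad\text{for }1\le k<n .
\end{equation}
By considering the last $k\ge0$ with $|S_k|\le\sqrt T$, we see that
\[
|S_n|\le\sqrt T+\max_k|\Delta_k|+T^{-1/2}\sum_{k=1}^{n-1}|S_k||\Delta_{k+1}| .
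\]
The bound \eqref{eq.osc} gives $\EE_t\max_k|\Delta_k|\le C\sqrt{T\log n}$ and $\EE_tS_n^4\le C(nT)^2$. H\"older's inequality then gives $\EE_t|S_n|\ge cV_*^{3/2}\sqrt{nT}$. We can thus fix $n$, independently of $T$, such that $\EE_t|S_k||\Delta_{k+1}|\ge T/n$ for some $1\le k<n$.

Put $r=s+(k+1)T$ and $f=X-X_{s+kT}$, and take the wall $\{x^1=0\}$. The heights of $f_s$ and $f_r$ are $|S_k|$ and $|\Delta_{k+1}|$. By the Paley--Zygmund inequality and \eqref{eq.osc}, both are at least $2\gamma\sqrt T$ with a probability of at least $2q$. Here, $\gamma,q>0$ do not depend on $T$. Again by \eqref{eq.osc}, we can fix $M$ and $b\in(0,1/6)$ such that, with a probability of at least $q$,
\begin{equation}\label{eq.good4}
|\bar f|\le M\sqrt T\ \text{ on }[s,r],\qquad h(\bar f)\ge\gamma\sqrt T\ \text{ on }L\cup L',
\end{equation}
where $L=[s,s+3bT]$ and $L'=[r-3bT,r]$.

\emph{Step 2.} We bound $K(s,r)$ on the event \eqref{eq.good4}. Let $I,I'$ be the middle thirds of $L,L'$. Let $\mathcal N$ be the product of the times which $Y$ spends within the distance $1$ of $\bar f$ during $I$ and during $I'$. Let $\mathcal H$ be the event that $Y^1>0$ on $[s,r]$.

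Between points at heights of order $\sqrt T$ and at a distance $O(\sqrt T)$, the Dirichlet heat kernel of the half-space is at least $cT^{-2}$ for times in $[T,nT]$, see \eqref{eq.kernel}. From such heights, the wall is avoided during a further time $nT$ with a probability of at least $c$. Hence, $\int_{\mathcal H}\mathcal N\dd m\ge c|I||I'|T^{-2}\ge c$. The free heat kernel gives
\[
\int\mathcal N^2\dd m\le C|I||I'|\,T^{-2}\Big(\int_0^\infty\min\{1,u^{-2}\}\dd u\Big)^2\le C .
\]
By the Cauchy--Schwarz inequality, $m(\mathcal H\cap\{\mathcal N>0\})\ge c_1$ with a constant $c_1>0$.

Next, let $\mathcal C$ be the set of traps with a contact in $I$, a contact in $I'$, and a contact outside $L\cup L'$. A contact is a hit of $\bar f$ or of $\theta\bar f$. We cover the three time sets by intervals of length at most $1$ and apply Lemma~\ref{lem.hits} with $j=3$. All gaps are at least $bT/2$, and the products of the weights have bounded expectations by \eqref{eq.osc}. There are $O(T^2)$ choices for the intervals in $I$ and $I'$. The sum of $(g_1g_2)^{-2}$ over the remaining interval is $O(T^{-3})$. Therefore, $\EE_t\,m(\mathcal C)\le C/T$.

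For large $T$, the event \eqref{eq.good4} and the bound $m(\mathcal C)\le c_1/2$ thus hold together with a probability of at least $q/2$. In this case, Lemma~\ref{lem.ising} applies to $\mathcal B=(\mathcal H\cap\{\mathcal N>0\})\setminus\mathcal C$ with $N=2$ and gives $K(s,r)\ge\lambda c_1/8$. Lemma~\ref{lem.sign} now shows
\[
-\EE_t[S_k\Delta_{k+1}]=\EE_t[f^1_sf^1_r]\ge\tfrac q2\,\gamma^2T\tanh(\lambda c_1/8),
\]
which contradicts \eqref{eq.defect}.
\end{proof}

\section{Conclusion}\label{sec.conclusion}
We determined the displacement exponent of a Brownian particle which survives among Brownian traps, for all dimensions and all parameters. For $d=1$, this proves the conjectured exponent $1/3$ in the Brownian model. The critical dimension turned out to be four. The exponents result from two horizontal variations of the moving inclusion, a shear and a reflection, whose bounds match for $d=3$. We have not determined the factors $t^{o(1)}$ for $d\le4$, nor a limit law for $d\ge5$. The lattice model of \cite{ADS1} has not been treated.

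\appendix
\section{Estimate of the coupling}\label{sec.appendix}
This appendix proves Lemma~\ref{lem.coupling}. We write $a\gtrapprox b$ if $a\ge b\exp(-C\sqrt\ell)$, so that powers of $\ell$ can be ignored. The Dirichlet heat kernel of a half-space is
\begin{equation}\label{eq.kernel}
q_u(x,x')=(2\pi u)^{-d/2}e^{-|x-x'|^2/(2u)}\big(1-e^{-2\varrho\varrho'/u}\big),
\end{equation}
where $\varrho,\varrho'$ are the distances of $x,x'$ from its boundary.

Choose coordinates such that the wall is $\{x^1=0\}$, the path $\bar f$ lies in $\{x^1\ge0\}$, and $|\bar f|\le2R$. Let $U$ be the closed ball of radius $3R$ around the origin, and let $Q$ be the open ball of radius $R$ around $5R\mathbf e_1$. A trap outside $U$ has no contact.

We first bound the state and the adjoint state of the tube outside $U$. They are minorants of $v$ and $p$ for all the tubes $f^\sigma$.

\begin{lemma}\label{lem.state}
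A trap which starts in $Q$ avoids $U$ during a time $t$ with a probability $\gtrapprox v_*$, where $v_*=R/\sqrt t$ for $d=1$ and $v_*=1$ for $d=2,3$.
\end{lemma}
\begin{proof}
For $d=1$, the reflection principle gives the bound $c\min\{1,R/\sqrt t\}$, and $R/\sqrt t\le\ell^{1/8}$. For $d=2$, the trap reaches the radius $t^2$ before $U$ with a probability of at least $c/\ell$. It reaches this radius before time $t$ with a probability of at most $Ce^{-ct}$. For $d=3$, it never enters $U$ with a probability of at least $1/4$.
\end{proof}

To an interval $I=[s,s+\tau_0]\subset L\cup L'$, we attach the \emph{window} $I^+=[s-D,s+\tau_0+D]$. It may extend beyond $[0,t]$, since $Y$ is two-sided.

\begin{lemma}\label{lem.visit}
Consider a trap which is in $Q$ at the start of $I^+$. With a probability $\gtrapprox\pi_*$, it stays in $\{x^1>A/2\}$ during $I^+$, has a contact in $I$, and is in $Q$ at the end of $I^+$. Here, $\pi_*=1$ for $d=1,2$ and $\pi_*=1/R$ for $d=3$.
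\end{lemma}
\begin{proof}
Let $\mathcal H$ be the event formed by the first and the last requirement. Let $\mathcal N$ be the time during $I$ for which $|Y_u-\bar f_u|\le1$. By condition (3), a point $x'$ with $|x'-\bar f_u|\le1$ and $u\in I$ lies in $U$ and has a height of at least $3A/4$. For the half-space $\{x^1>A/2\}$, formula \eqref{eq.kernel} thus gives $q_{u'}(x,x')\gtrapprox R^{-d}$ for $x\in Q$ and $D\le u'\le2D$. We use this before and after the time $u$ and obtain
\[
\mathrm{E}[\mathcal N1_{\mathcal H}]\gtrapprox\tau_0R^{-2d}|Q|\gtrapprox R^{2-d}.
\]
On the other hand, the free heat kernel gives
\[
\mathrm{E}\,\mathcal N^2\le C\tau_0D^{-d/2}\int_0^{\tau_0}\min\{1,u^{-d/2}\}\dd u\le C\ell^{d/4}R^{2-d}G,
\]
where $G=R,\ \ell,\ 1$ for $d=1,2,3$, respectively. By the Cauchy--Schwarz inequality, the event $\mathcal H\cap\{\mathcal N>0\}$ has a probability $\gtrapprox R^{2-d}/G\gtrapprox\pi_*$.
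\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem.coupling}]
We may assume that $L$ precedes $L'$ and that they lie in different excursions $j,j'$. In each of $L$ and $L'$, select intervals of length $\tau_0$ whose starting points have the spacing $4D$. We can select at least $\tau/(8D)\ge\tau/(8R^2)$ of them in each. All their windows are pairwise disjoint.

For selected intervals $I\subset L$ and $I'\subset L'$, let $\mathcal B(I,I')$ be the set of traps which
\begin{itemize}
\item avoid $U$ during the time $t$ before $I^+$ and during the time $t$ after $I'^+$,
\item are in $Q$ at the start of $I^+$ and of $I'^+$, and behave as in Lemma~\ref{lem.visit} on both windows,
\item stay in $\{x^1>3R\}$ between the two windows.
\end{itemize}
The gap between the windows has a length in $[D,3T]$. By \eqref{eq.kernel} for the half-space $\{x^1>3R\}$, the passage from $Q$ to $Q$ across this gap has a probability $\gtrapprox(R^2/T)^{1+d/2}$. Here, we used $R^2/T\le\sqrt\ell$. At the start of $I^+$, the position is distributed by Lebesgue measure, and the past is conditionally independent of the future. The Markov property and the two preceding lemmas therefore yield
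\[
m\big(\mathcal B(I,I')\big)\gtrapprox R^d\cdot v_*\cdot\pi_*\,(R^2/T)^{1+d/2}\,\pi_*\cdot v_* .
\]
The first factor $v_*$ stems from the state and the last one from the adjoint state.

A trap in $\mathcal B(I,I')$ visits $U$ during $I$ and during $I'$, but at no time of $[0,t]$ outside $I^+\cup I'^+$. Hence, the sets $\mathcal B(I,I')$ are pairwise disjoint. We check that their union $\mathcal B$ satisfies the hypotheses of Lemma~\ref{lem.ising}.

All contacts occur in the two windows. From the start of the first window to the end of the second one, the height of the trap exceeds $A/2>1$. This proves (a). At a contact, $\bar f$ has a height of at least $A/2-1>A/4$. By condition (2), contacts in different excursions of $\bar f$ are more than $\tau_0$ apart. Thus, (b) holds with $N\le2(3D/\tau_0+1)\le C\sqrt\ell$, and $2^{-N}\gtrapprox1$. Lemma~\ref{lem.ising} now gives
\[
K_{\{j,j'\}}\gtrapprox\Big(\frac\tau{R^2}\Big)^2R^dv_*^2\pi_*^2\Big(\frac{R^2}T\Big)^{1+d/2}
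=\Big(\frac\tau T\Big)^2\times
\begin{cases}
(R^3/t)\,(T/R^2)^{1/2},&d=1,\\
R^2,&d=2,\\
R^2/\sqrt T,&d=3.
\end{cases}
\]
We have $(\tau/T)^2\ge t^{-\varepsilon}$, $T/R^2\gtrapprox1$, $T\le t$ and $R\ge t^{\xi_d+\varepsilon}$. In all three cases, it follows that $K_{\{j,j'\}}\gtrapprox t^{\varepsilon}$. This exceeds $t^{\varepsilon/2}$ for large $t$.
\end{proof}

\end{document}
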